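\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Defocusing and blowup for scalar wave equations]
{Defocusing does not prevent blowup for supercritical scalar wave equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p>5$ we construct a smooth odd defocusing nonlinearity, growing at most like $|u|^p$, for which the real scalar wave equation in $\R^3$ has solutions that blow up in finite time. The data are smooth, radial, compactly supported and of arbitrarily small energy. The potential is $u^6$ times a positive nondecreasing function of $|u|$. Thus the exponent $5$ in the classical global regularity theory cannot be increased.
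\end{abstract}

\maketitle

\section{Introduction}

This note concerns real-valued solutions of the Cauchy problem
\begin{equation}\label{e:W}
\begin{cases}
\partial_t^2u-\Delta u+f(u)=0\\
(u,\partial_tu)|_{t=0}=(u_0,u_1)
\end{cases}
\end{equation}
in $\R^3$, where $f$ is smooth and odd. We write $F(s)=\int_0^sf$. The equation is called defocusing if $sf(s)\ge0$ (see for instance \cite{Stra,IMM}). All the terms of the conserved energy $\int\frac12|\nabla_{t,x}u|^2+F(u)$ are then nonnegative.

If $f$ grows at most like $|u|^p$ with $p<5$, smooth data have global smooth solutions. This goes back to J\"orgens \cite{J}. The critical equation $f=u^5$ was treated by Rauch \cite{R} for small energy, by Struwe \cite{Stru} for radial data and by Grillakis \cite{G} in general, and Tao \cite{T1} gained a logarithm in the radial case. For $p>5$ one has global weak solutions \cite{Se,Stra} and several instability results \cite{L,IMM}.

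It is a classical question whether the defocusing sign still prevents singularities beyond the critical growth. Tao \cite{T2} showed that it does not for \emph{systems} in $\R^3$, by designing a positive potential in $40$ unknowns. After the work \cite{MRRS} on the Schr\"odinger equation, blowup for certain pure powers was proved for complex-valued waves in dimensions $d\geq4$ in \cite{SWZ1}, and for real-valued waves in dimensions $d\ge6$ in \cite{CIP}; on the real-valued case see also \cite{SWZ2}. We know of no earlier example of blowup for a scalar defocusing equation in $\R^3$ with growth close to the critical one. We show that such examples exist for every supercritical growth rate.

\begin{theorem}\label{t:main}
Let $p>5$. Then there exist
\begin{itemize}
\item[(i)] an odd function $f\in C^\infty(\R)$,
\item[(ii)] radial data $(u_0^n,u_1^n)\in C_c^\infty(\R^3)\times C_c^\infty(\R^3)$ and positive times $T_n\to0$,
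\end{itemize}
such that:
\begin{itemize}
\item[(a)] $sf(s)\ge6F(s)>0$ for $s\neq0$, and $|f^{(j)}(s)|\le C_j(1+|s|)^{p-j}$ for all $j\geq 0$,
\item[(b)] the energy and the $H^1\times L^2$ norm of $(u_0^n,u_1^n)$ tend to $0$,
\item[(c)] the solution $u^n$ of \eqref{e:W} is smooth in the cone $\{0\le t<T_n,\ |x|\le T_n-t\}$, and
\[
\limsup_{t\uparrow T_n}u^n(t,0)=+\infty,\qquad \liminf_{t\uparrow T_n}u^n(t,0)=-\infty .
\]
\end{itemize}
\end{theorem}

The first inequality in (a) says that $F(s)/s^6$ is nondecreasing in $|s|$. The Morawetz and dilation identities therefore have the same favorable signs as for the quintic equation. Compared with \cite{T2}, the number of unknowns drops from $40$ to $1$. Finite speed of propagation also gives the following.

\begin{theorem}\label{t:main-2}
Let $f$ be the function constructed for Theorem \ref{t:main}, let $d\ge3$ and let $T>0$. The data in $C_c^\infty(\R^d)\times C_c^\infty(\R^d)$ for which \eqref{e:W} has no smooth solution on $[0,T]\times\R^d$ are dense in $H^1\times L^2$.
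\end{theorem}

The cascade in the proof is in the spirit of the transport examples of Depauw \cite{D} and of De Lellis and Giri \cite{DG}. There a single step turns a pattern into a finer copy of itself, and rescaled copies of the step are run on geometrically shrinking time intervals. The example is then made autonomous by storing the schedule in an extra coordinate. Here the schedule is stored in the size of $u$. Choosing the potential to suit the solution is the idea of \cite{T2}, but a scalar $u$ cannot embed space-time in its target, so we need a different mechanism.

The potential $F$ will have thin steep walls. When $u$ falls off a wall along an almost null surface, the released energy goes into a very thin incoming pulse, much as in the thin-wall picture of Coleman \cite{C}. The pulse focuses and carries $u$ over the next wall, which has the opposite sign and is much farther from $0$. A small bump in $f$, found by inverting an Abel transform, gives the pulse the shape needed to repeat the process.

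Our $f$ is not monotone, and the proof relies on this. Theorem \ref{t:main} does not decide whether blowup occurs in $\R^3$ for convex potentials, and in particular for $f=|u|^{p-1}u$.

\section{Construction of one stage of the cascade}

In this section we build the step which will be iterated in Section \ref{s:proofs}. Fix an odd $k\ge7$ with $5+\frac4{k-1}<p$ and set
\[
\gamma=\frac{k-1}{2k},\qquad \nu=\frac2{k-1},\qquad \mu=5+\nu,\qquad\text{so that}\quad 1+\frac2\gamma=\mu+\nu<p .
\]
Fix $\theta\in(0,\frac12)$ with $\mu_1:=(\mu+1)\frac{1-\theta}{1+\theta}>6$. The other parameters are chosen in the order
\[
\sigma,\ M_0,\ \delta,\ \delta_1,\ \Delta,\ \xi_0,\ S,\ B,\ \vartheta,\ h,\ M,\ \ep ,
\]
with $M_0,S,B,M$ large and the others small. From now on $\Delta$ is a number. From Step 3 on, the constants in $\lesssim$ and $\asymp$ depend only on the parameters preceding $S$. The constants $C_B$ and $C_h$ may depend on all the parameters up to $B$, respectively $h$. They never depend on $M$ or $\ep$. The notation $o(1)$ refers to $h\to0$.

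\subsection{Step 1. Level disks and their profiles.}
All functions are radial and are extended evenly to $r<0$. In this section $x=t-r$ and $y=t+r$. For $Z=(y-x)u$ the equation reads
\begin{equation}\label{e:Z}
Z_{xy}=-\tfrac r2f(u).
\end{equation}
The free waves are the averages $\av q:=\frac1{y-x}\int_x^yq$. In each region that we consider, $u$ will be shown to stay in a known bounded interval. We may cut off $f$ outside a larger interval and regard $u$ as a global smooth solution. Thus only a priori estimates are needed.

Fix a cone $\{y\le\bar y\}$. A \emph{level disk} $\Gamma_s$ is a smooth spacelike graph $t=t(r)$, extending from the axis to $\{y=\bar y\}$, on which $u=s$ and $u_t\ne0$. We parametrize it by $\tau=t(r)+r$, with $r$ of both signs. Then $\tau$ ranges over an interval $I_s=[x_s,\bar y]$, and $r\mapsto-r$ induces an involution $\tau\mapsto\tau^*$. A point $(x,y)\in\Gamma_s$ with $r\ge0$ carries the two parameters $x$ and $y=x^*$.

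The \emph{profile} of $\Gamma_s$ is $g_s=u+r(u_t+u_r)$, as a function of $\tau$. Thus $g_s(y)=Z_y$ and $g_s(x)=-Z_x$. With $d=g_s-s$ and $d^*(\tau)=d(\tau^*)$ we have
\begin{equation}\label{e:d}
d(y)=2ru_y,\qquad d(x)=-2ru_x,\qquad \partial_\tau\tau^*=\frac d{d^*},\qquad\int_\tau^{\tau^*}d=0 .
\end{equation}
So $d$ has a single simple zero $\tau_0$, which corresponds to the axis. Define
\[
V=\frac{(\tau-\tau^*)^2}{4d^*}=\frac{r^2}{d^*},\qquad E=\frac{(\tau+\tau^*)(3\tau-\tau^*)}4=t^2+2rt .
\]
Along a null ray, \eqref{e:Z} and \eqref{e:d} give, for fixed $\tau$,
\begin{equation}\label{e:ode}
\partial_sg_s=f(s)\,V .
\end{equation}
If $f$ equals a constant $c$ on one side of the level $s$, then matching Cauchy data gives on that side
\begin{equation}\label{e:const}
u=-\tfrac c2t^2+\av q,\qquad q=g_s+\tfrac c2E .
\end{equation}

The right hand side of \eqref{e:ode} loses no derivative, even at the axis:
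\begin{itemize}
\item[(V)] Let $j\ge3$. Assume $I_s\subset[-K,K]$, $|I_s|\ge1/K$, $\|d\|_{C^j}\le K$ and $|d|\ge|\tau-\tau_0|/K$. Then $\tau^*$, $V$ and $E$ are bounded by $C(K,j)$ in $C^j$, and by $C(K,j)(1+\|d\|_{C^{j+1}})$ in $C^{j+1}$.
\end{itemize}
To see this, translate so that $\tau_0=0$. Let $\mathcal X$ be the space of functions $\phi$ with $\tau\phi\in C^j$. Its norm is equivalent to $\|\phi\|_{C^{j-1}}+\|\tau\phi^{(j)}\|_\infty$, so smooth functions of elements of $\mathcal X$ belong to $\mathcal X$. Now $\phi=d/\tau\in\mathcal X$, hence
\[
\Phi:=\tau^{-2}\int_0^\tau d=\int_0^1\beta\phi(\beta\tau)\,d\beta\in\mathcal X,\qquad|\Phi|\ge\frac1{2K}.
\]
Therefore $\Psi=\tau|\Phi|^{1/2}$ is bounded in $C^j$, and $\Psi'=|d|/(2|\Psi|)$ is bounded below. It follows that $\tau^*=\Psi^{-1}(-\Psi)\in C^j$ and that $V/\tau=(1-\tau^*/\tau)^2/(4d^*/\tau)\in\mathcal X$. If we differentiate each of these formulas once more, the new derivatives appear linearly. This proves (V).

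By \eqref{e:d}, a family of level disks can be continued to the future as long as $|d|/|\tau-\tau_0|$ and $|I_s|$ stay bounded below. The intervals $I_s$ shrink in the process. Thus (V), \eqref{e:ode} and Gronwall's lemma give:
\begin{itemize}
\item[(P)] Under the assumptions of (V), let $s'$ be a later level for which $\omega_0=|s'-s|+|\int_s^{s'}|f||$ is small in terms of $K$ and $j$. Then level disks foliate the region up to $\Gamma_{s'}$. The function $d$ changes by at most $C(K,j)\omega_0$ in $C^j$, and $1+\|d\|_{C^{j+1}}$ grows at most by a factor $C(K,j)$.
\end{itemize}
Note that only the integral of $|f|$ enters.

\subsection{Step 2. The pattern.}
The pattern to be reproduced is a bounce under the constant force $f=2$. For a function $q$ put
\[
U[q]=-t^2+\av q,\qquad Z[q]=(y-x)U[q].
\]
The choice $q(\tau)=\tau$ gives $U=t-t^2$. We add to it a thin outgoing ripple.

Fix $N\in C_c^\infty(\R)$ such that $N(X)=X-(X-1)^k$ near $1$, $N<1$ on $(-\infty,1)$, and $-\frac14\le N'<1$ for $X\ne1$. The value of $(y-x)(t-t^2)$ at $y=3$ is $\varphi(x)=-\frac14(9-x^2)(1+x)$, and $\varphi(-1)=0$, $\varphi'(-1)=-2$. Let $R=-\sigma N(-\varphi/\sigma)$ near $-1$ and $R=0$ elsewhere. Let $x_0=-1+O(\sigma)$ solve $\varphi(x_0)=-\sigma$, and put $q_0(\tau)=\tau+R'(\tau)$. For $y\ge-\frac12$ we have
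\[
Z[q_0]=(y-x)(t-t^2)-R(x),\qquad R=O(\sigma),\qquad -2-O(\sigma)\le R'\le\tfrac12+O(\sigma).
\]
We fix $\sigma$ so small that $U=U[q_0]$ and $Z=Z[q_0]$ have the following properties. The last two refer to $\mathcal D=\{\frac14\le t\le\frac{11}{10},\ r\geq 0,\ y\le4\}$.
\begin{itemize}
\item[(M1)] Near $t=0$ the zero set of $U$ is a spacelike surface with $U_t>0$, the \emph{entry surface}. Its profile $d_0$ equals $\tau$ for $|\tau|\ge2$ and is larger than $-4$ on $[-2,2]$.
\item[(M2)] In $\mathcal D$ the zero set is a graph $y=Y(x)$ near $t=1$, and $0<U<1$ before it. On this graph $U_y<0$. Also $U_x<0$ on it, except at the point $(x_0,y_*)$, $y_*=3$, where $-Z_x(x,y_*)=\kappa(x-x_0)^{k-1}+O(|x-x_0|^k)$ with $\kappa>0$.
\item[(M3)] For some $m_1>\frac14$ the set $\{U\ge m_1\}$ lies in $\mathcal O=\{|x+1|,|y-2|<\frac1{10}\}$. The maximum $m$ of $U$ on $\{x\le x_0\}$ exceeds $m_1$. It is attained at a single point $(x_0,y_m)$, where $U_x>0>U_{yy}$.
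\end{itemize}
Only the ripple needs checking. For (M1), there $Z_x=1-R'+O(\sigma)$ and $Z_y=1+O(\sigma)$. For (M2), with $X=-\varphi/\sigma$ we have $Z(x,3)=-\sigma(X-N)$ and $-Z_x(x,3)=|\varphi'|(1-N')$. Since $Z_y=-2+O(\sigma)$, passing from $y=3$ to $y=Y(x)$ changes $Z_x$ by $O(\sigma|X-N|)=O(\sigma(1-N'))$. For (M3), the maximum of $U$ in $y$ is $\frac14+\frac\sigma3N(X)+O(\sigma^2)$, and this expansion holds in $C^1$ with respect to $X$.

For $q$ close to $q_0$ let $y_*$ be the zero of $Z[q](x_0,\cdot)$ near $3$, and set
\[
J(q)=\big(\partial_x^jZ[q](x_0,y_*)\big)_{j=1}^{k-1}.
\]
Let $\mathcal Q$ be the set of smooth $q$ on $[-\frac72,4]$ such that
\[
\|q-q_0\|_{C^{k-1}}\le\delta,\qquad\|q\|_{C^k}\le M_0,\qquad\|q\|_{C^{k+1}}\le M,\qquad J(q)=0 .
\]
Here $M_0$ is the bound which (V) gives for $\|d+E\|_{C^k}$ when $\bar y=4$ and $d$ lies in a fixed small $C^k$ neighborhood of $d_0$. By \eqref{e:const}, $q_0\in\mathcal Q$. For small $\delta$, (M2) and (M3) hold uniformly for $q\in\mathcal Q$, with $y_*,\kappa,m,y_m$ close to their values for $q_0$. For (M2) this follows from $J(q)=0$ and Taylor's formula near $x_0$, and from closeness elsewhere.

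Finally, let $\psi$ be a cutoff supported near $-1$ and equal to $1$ near $x_0$. For $\lambda\in\R^{k-1}$ with $|\lambda|\le\delta_1$ put
\[
q_\lambda=q_0-\partial_\tau\Big(\psi(\tau)\sum_{j=1}^{k-1}\lambda_j\frac{(\tau-x_0)^j}{j!}\Big),\qquad\text{so that}\quad J(q_\lambda)=\lambda .
\]
We take $\delta_1$ so small that $\|q_\lambda-q_0\|_{C^k}\le\delta/2$ and that (M1) holds for $q_\lambda$, with an entry profile $d_\lambda$ well inside the above neighborhood of $d_0$.

\subsection{Step 3. The refining step.}
Fix a smooth nondecreasing $\eta$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. A smooth odd $f$ on $\{|s|\le B+\frac14\}$ is called \emph{prepared} if $f>0$ for $s>0$, $F(B)\le1$, and, for some $c\in(0,1]$,
\begin{equation}\label{e:wall}
f(s)=c+(2-c)\,\eta\Big(\frac{s-B}\ep\Big)+\frac\Delta\ep\,\eta'\Big(\frac{s-B}\ep\Big)\qquad\text{for }s\ge B-S .
\end{equation}
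The interval $[B-\ep,B]$ is the wall. The rest of the section proves the following.
\begin{itemize}
\item[(S)] Let $f$ be prepared and $q\in\mathcal Q$. There are $\ell\asymp h^k$, $A\asymp B^{-1}\ell^{-\gamma}$, $y_c\in(2.9,3.1)$ and an extension of $f$ to $\{|s|\le A(B+\frac14)\}$ with these properties. The solution $u$ which has the Cauchy data of $B+U[q]$ on $\{t=\frac14,\ y\le4\}$ is smooth, with $|u|<A(B+\frac14)$, on
\[
\Omega=\{\tfrac14\le t\le y_c+\tfrac\ell4,\ r\geq0,\ y\le\bar y\},\qquad\bar y:=y_c+4\ell .
\]
The function $\tilde f(s)=\ell^2A^{-1}f(As)$ is prepared. On $\{t=\frac14,\ y\le4\}$ the function $\tilde u(t,r)=-A^{-1}u(y_c+\ell t,\ell r)$ has the Cauchy data of $B+U[\tilde q]$ for some $\tilde q\in\mathcal Q$.
\end{itemize}
Since $f$ is odd, $\tilde u$ solves the equation with nonlinearity $\tilde f$.

We describe the extension now. On $[B,B+1]$ we set $f(s)=2+e(s-B)$, where $e=o(1)$ is supported in $(m_1,1)$. The function $e$ and the numbers $\ell$ and $A$ are defined in Step 4. Using fixed cutoffs, we pass from $2$ to $2(s/B)^\mu$ on $[B+1,B+2]$, and from $2(s/B)^\mu$ to the constant $2A^\mu$ on $[A(B-2S),A(B-S)]$. For $s\ge A(B-S)$ we require that $\tilde f$ has the form \eqref{e:wall} with
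\[
\tilde c=2\ell^2A^{\mu-1}\le C_B\ell^{\gamma\nu}=o(1).
\]
If $B$ is large in terms of $S$, then
\begin{equation}\label{e:power}
1-\theta\le\frac{f(s)}{2(s/B)^\mu}\le1+\theta\qquad\text{for }B\le s\le A(B-\ep).
\end{equation}
In particular $\tilde F(B)\le\Delta+o(1)$, so $\tilde f$ is prepared.

\subsection{Step 4. Shaping the exit surface.}
Fix $|\lambda|\le\delta_1$. We first encode $d_\lambda$ in a function $W$. For $\tau\in[-30,10]$ put
\[
\Pi(\tau)=1+\frac{d_\lambda(\tau)}B,\qquad X(\tau)=-\int_0^\tau\Pi^2,\qquad W_0(X(\tau))=\Pi(\tau)^{-2}.
\]
Let $W=W_0$ on $[-6,21]$ and $W=X^{k-1}$ outside $[-7,22]$, and interpolate with fixed monotone cutoffs. Then $W\asymp(1+|X|)^{k-1}$, and $\Theta=W-X^{k-1}$ is bounded in $C_c^\infty$ uniformly in $B$ and $\lambda$. For $X\ge\frac52$ we have $W'/W\ge C_B^{-1}X^{-1}$, and $W'/W\gtrsim X^{-1}$ where in addition $W\ge\frac32$.

Consider the Abel transform $\mathcal A\chi(X)=\int_\R\chi(X-\zeta^2)\,d\zeta$. It satisfies $\mathcal A^2\chi(X)=\pi\int_{-\infty}^X\chi$. Hence $\chi_\infty=\mathcal A\Theta'/\pi$ solves $\mathcal A\chi_\infty=\Theta$. It vanishes for $X<-7$, and $|\partial^j\chi_\infty|\le C_jX^{-3/2-j}$ for large $X$. Cutting it off smoothly at a large scale $L_0$ changes $\partial^j\mathcal A\chi_\infty$ by $O(L_0^{-1}(1+|X|)^{-j})$. We thus find $\chi\in C_c^\infty$, depending continuously on $\lambda$, with
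\begin{equation}\label{e:abel}
(1+|X|)^j\,|\partial^j(\mathcal A\chi-\Theta)|\le\vartheta\qquad(0\le j\le k).
\end{equation}

Write $U^0=U[q]$ and $Z^0=Z[q]$. Let $\alpha$, $\beta$, $r_m$ be the values of $U^0_x$, $-\frac12U^0_{yy}$, $r$ at $(x_0,y_m)$. We define
\[
e(s)=\frac{2\kappa}{r_m}\sqrt{\frac\beta\alpha}\;h^{k-3/2}\,\chi\Big(\frac{s-m}{\alpha h}\Big).
\]
Let $U=Z/(y-x)$ solve $Z_{xy}=-\frac r2(2+e(U))$ in $\mathcal D$, with the data of $U^0$. Put $\xi=x-x_0$ and $\av\xi=|\xi|+h$. For $|\xi|\le2\xi_0$ we denote by $O_*(G)$ any function whose $j$-th derivative in $x$ is $\lesssim G\av\xi^{-j}$ for $0\le j\le k$, with constants independent of $\xi_0$. We claim that
\begin{equation}\label{e:shape}
-Z_x(x,y_*)=\kappa h^{k-1}W(\xi/h)\big(1+O_*(\av\xi+\vartheta)\big).
\end{equation}

The difference $z=Z-Z^0$ solves $z_{xy}=-\frac r2e(U^0+\frac z{2r})$. By (M3) the source is supported in $\mathcal O\cap\{\xi\ge-Lh\}$, for some large $L$ depending on $\chi$. No signal from $\mathcal O$ reaches the axis within $\mathcal D$, so $z$ is the double integral of the source. Induction on $j$ gives $|\partial_x^jz|\le C(\chi)h^{k-3/2-j}$ for $j\le k$. The chain rule then yields
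\[
\big|\partial_x^j\big(e(U)-e(U^0)\big)\big|\le C(\chi)h^{2k-4-j}=o(1)\av\xi^{k-1-j}\qquad(j\le k).
\]
Also $-Z^0_x(x,y_*)=\kappa\xi^{k-1}+O_*(\av\xi^k)$. So \eqref{e:shape} follows once we show that
\begin{equation}\label{e:born}
H(x):=\frac12\int r\,e(U^0)\,dy=\kappa h^{k-1}\Theta(\xi/h)+O_*(\vartheta\av\xi^{k-1}).
\end{equation}
Note that $U^0$ is bounded in $C^{k+1}(\mathcal O)$ in terms of $M_0$.

For $\xi\ge Lh$ we have $|U^0_y|\asymp\xi^{1/2}$ on the support of the integrand, which has length at most $C(\chi)h\xi^{-1/2}$. We apply $j$ times the identity
\[
\partial_x\int G\,e(U^0)\,dy=\int\Big(G_x-\partial_y\frac{G\,U^0_x}{U^0_y}\Big)e(U^0)\,dy
\]
and obtain $|\partial^jH|\le C(\chi)(h/\xi)^{k-1/2}\xi^{k-1-j}$. This gives \eqref{e:born} for $\xi\geq Lh$ if $L$ is large enough. For $\xi\le-Lh$ we have $H=0$. For $|\xi|\le Lh$, substitute $\xi=hX$ and $y=y_m+(\alpha h/\beta)^{1/2}\zeta$. As $h\to0$, the function $(U^0-m)/(\alpha h)$ converges locally uniformly to $X-\zeta^2$, together with $k$ derivatives in $X$. Hence $h^{1-k}H\to\kappa\mathcal A\chi$ in $C^k([-L,L])$, and \eqref{e:abel} completes the proof of \eqref{e:born}.

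Let $y=Y(x)$ now denote the zero set of $U$. On it put $a=-Z_x$ and $b=-Z_y$, so that $Y'=-a/b$. Let $r_*$ and $b_*$ be the values of $r$ and $-Z_y^0$ at $(x_0,y_*)$. For $y\ge\frac52$ we have $Z_y=Z_y^0$ and $Z_{xy}=-r$. Integrating $z_x$ from $\xi=-Lh$ gives $|Z(x_0,y_*)|\le C(\chi)h^k$. Hence $|Y-y_*|\lesssim(\av\xi+\vartheta)\av\xi^{k-1}$. Induction on the number of derivatives, using \eqref{e:shape}, gives
\begin{equation}\label{e:ab}
a=\kappa h^{k-1}W(\xi/h)\big(1+O_*(\av\xi+\vartheta)\big),\quad b=b_*+O_*(\av\xi),\quad r=r_*+O_*(\av\xi).
\end{equation}
For $|\xi|\ge\xi_0$ the signs in (M2) persist, because $z=o(1)$ in $C^1$ and $z=0$ for $y\le\frac32$. The whole zero set is therefore spacelike. Before it $0<U<1$, and so $u=B+U$ there. We set
\[
\ell=\frac{\kappa h^k}{b_*},\qquad\Lambda=\Big(\frac{2\Delta r_*^2b_*}\kappa\Big)^{1/2}h^{-\frac{k-1}2},\qquad A=\frac\Lambda B,\qquad y_c=Y(x_0).
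\]
Note that $\ell$ and $A$ do not depend on $\lambda$.

We have obtained a level disk $\Gamma_B$ in $\{y\le\bar y\}$ with $d(x)=a$ and $d(y)=-b$. On its part $|\xi|\le2\xi_0$, for both parameters $x$ and $y$,
\begin{equation}\label{e:top}
\|d\|_{C^k}\le C_h,\qquad|d^{(k+1)}|\le M+C_h .
\end{equation}
Indeed, $\partial_x^{k+2}z$ and $\partial^{k+1}\tau^*$ are controlled by $h$ and $\|q\|_{C^k}$. So $q^{(k+1)}$ is the only term of $d^{(k+1)}$ which is not bounded by $C_h$.

\subsection{Step 5. Falling off the wall.}
We let $s$ decrease from $B$ to $B-\ep$. The integral of $f$ over this range is $\Delta+O(\ep)$. In the smaller cone $\{y\le\frac32\}$ the function $d$ is $C^3$-close to $1-\tau$, so (P) applies there if $\Delta$ is small. Outside that cone $r\ge\frac14$. With $a=d(x)$ and $b=-d(y)$, \eqref{e:ode} reads
\begin{equation}\label{e:fall}
-\partial_sa=\frac{fr^2}b+1\quad(x\text{ fixed}),\qquad-\partial_sb=\frac{fr^2}a-1\quad(y\text{ fixed}).
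\end{equation}
So $a$ increases and $b$ decreases by at most $\ep$. Hence level disks exist down to $\Gamma_{B-\ep}$, and they move by at most $C_h\ep$.

Let $y_1=Y(x_0+\xi_0)$ and $\hat I=[y_1,\bar y]$. By \eqref{e:fall}, $|d|\lesssim1$ outside $\hat I$. Now fix a point of $\Gamma_{B-\ep}$ with $y\in\hat I$. Its causal past inside the wall is a curved triangle of diameter at most $C_h\ep$. Differentiating \eqref{e:ode} gives, for $j\ge1$,
\begin{equation}\label{e:odej}
\partial_sd^{(j)}=-f\,\frac{r^2}{(d^*)^2}\Big(\frac d{d^*}\Big)^j\,d^{(j)}(\tau^*)+f\,R_j,
\end{equation}
where $R_j$ involves only derivatives of order less than $j$. By Gronwall's lemma and induction, the derivatives of order at most $k$ are bounded by $C_h$ in the triangle. In particular $a$ and $b$ oscillate by at most $C_h\ep$ on each of its sections. Then \eqref{e:fall} shows that, up to errors $C_h\ep$, the ratio $a/b$ is constant and $ab$ increases by $2\Delta r^2$.

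From now on $a$ and $b$ are the values \eqref{e:ab} on $\Gamma_B$, at the point with the given $y$. Up to $C_h\ep$, the final value of $-d(y)$ is
\begin{equation}\label{e:bplus}
b_+=\Big(b^2+2\Delta r^2\frac ba\Big)^{1/2}=\Lambda\,W(\xi/h)^{-1/2}\big(1+O_*(\av\xi+\vartheta)\big).
\end{equation}
For $j=k+1$ apply Gronwall's lemma to the maximum, over a section of the triangle, of $a^{-k-2}|d^{(k+1)}(x)|$ and $b^{-k-2}|d^{(k+1)}(y)|$. By \eqref{e:odej} the growth rate is $(1+O(C_h\ep))fr^2/|dd^*|$. By \eqref{e:fall} its integral is $\log(b_+/b)+O(C_h\ep)$. With \eqref{e:top} we find on $\Gamma_{B-\ep}$
\begin{equation}\label{e:topout}
|d^{(k+1)}(y)|\lesssim b_+\,a^{-k-2}M+C_h .
\end{equation}
By interpolation, $-d\to b_+$ in $C^k(\hat I)$ as $\ep\to0$, uniformly in $q$ and $\lambda$. In the same way $\tau^*$, which is bounded by $C_h$ in $C^{k+1}(\hat I)$, converges to $Y^{-1}$ in $C^k(\hat I)$.

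We now pass to $v=B-u$. Let $\hat g$ be its profile on the disk $\{v=\ep\}$, and let $\hat E$ be the corresponding function $E$. Put $\varpi(\tau)=\bar y-\tau+\ell$. We have
\[
Y'=-\frac\ell hW(\xi/h)\big(1+O_*(\av\xi+\vartheta)\big),\qquad\varpi(Y(x))\asymp\av\xi^k\quad\text{if }Y(x)\in\hat I .
\]
Therefore \eqref{e:bplus}, \eqref{e:topout} and the properties of $W$ give the following, for small $\xi_0,\vartheta,h,\ep$.
\begin{itemize}
\item[(G1)] Outside $\hat I$ we have $|\hat g|\lesssim1$. On $\hat I$ we have $\hat g\asymp\varpi^{-\gamma}$ and, for $j\le k$,
\[
\varpi^{\gamma+j}|\hat g^{(j)}|+\varpi^j|\hat E^{(j)}|\lesssim1,\qquad
\varpi^{\gamma+k+1}|\hat g^{(k+1)}|+|\hat E^{(k+1)}|\lesssim\varpi^{2/k}M+C_h .
\]
\item[(G2)] $\hat g'\ge C_B^{-1}\varpi^{-\gamma-1}$ on $[y_1,y_c-3\ell]$. Moreover $\hat g'\gtrsim\varpi^{-\gamma-1}$ on the part of $\hat I$ where $\hat g\le\frac34\Lambda$.
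\item[(G3)] $\|A^{-1}\hat g(y_c+\ell\,\cdot)-B-d_\lambda\|_{C^k([-20,4])}\le C_B\vartheta$.
\end{itemize}
The factor $\varpi^{2/k}$ in (G1) comes from $\varpi^{k+1}a^{-k-2}\asymp\av\xi^2$. It is this gain which will let us recover the bound $M$.

\subsection{Step 6. Focusing.}
We follow the level disks $\{v=w\}$, with profiles $g_w$, up to $\bar w=B+(B-5)A$. On the way $u$ changes sign and crosses all the earlier walls. We show that this hardly affects the pulse.

Let $S\le w\le\bar w$ and $\rho=w^{-1/\gamma}$. For a disk with $I_w=[x_w,\bar y]\subset\hat I$ define
\[
\omega(\tau)=\min\Big\{\varpi(\tau),\ \tau-x_w+\frac{\ell^{1-\gamma}}w\Big\},\qquad
\|G\|_{w,j}=\max_{i\le j}\,\sup_{I_w}\,\omega^i|G^{(i)}| .
\]
For fixed $\tau$ the weight $\omega$ does not increase along a foliation. We need a weighted form of (V), valid for a level disk of any smooth function.
\begin{itemize}
\item[(V$'$)] There is $\delta_2>0$ with the following property. If $\|g_w-\hat g\|_{w,k}\le\delta_2w$, then $|I_w|\asymp\rho$ and $|d|\asymp\varpi^{-\gamma}|\tau-\tau_0|/\rho$, and
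\[
\frac w{\rho^2}\|V\|_{w,k}+\|E\|_{w,k}\lesssim1,\qquad
\frac w{\rho^2}\|V\|_{w,k+1}+\|E\|_{w,k+1}\lesssim M+C_h+\frac{\|g_w-\hat g\|_{w,k+1}}w .
\]
For $w>\Lambda/2$, and only then, $\delta_2$ and the constants also depend on $B$.
\end{itemize}
By \eqref{e:d} the mean of $g_w$ over $I_w$ is $w$. With (G1)--(G3) this gives the statements on $|I_w|$ and $|d|$, and shows that $\tau_0$ is at distance $\asymp\rho$ from both endpoints.

Take a $*$-invariant interval around $\tau_0$ whose length, and whose distance from the endpoints, are $\asymp\rho$. There $\omega\asymp\rho$, and the estimates follow from (V) after dividing lengths by $\rho$ and $d$ by $w$.

Outside this interval consider a pair $x<y=x^*$. We have $|d(x)|\asymp w$, $d(y)\asymp\varpi(y)^{-\gamma}$ and $\int_{x_w}^x|d|=\int_y^{\bar y}d$. Hence $x-x_w+\ell^{1-\gamma}/w\asymp\varpi(y)^{1-\gamma}/w$, which means that
\[
|\partial_\tau\tau^*|=|d/d^*|\asymp\omega(\tau^*)/\omega(\tau).
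\]
Moreover $\omega^j|d^{(j)}|\lesssim|d|$ there for $j\le k$. Differentiating $\partial_\tau\tau^*=d/d^*$, we get inductively $\omega(\tau)^j|\partial^j\tau^*|\lesssim\omega(\tau^*)$ for $1\le j\le k+1$. Since $r\lesssim\rho$ and $|d^*|\gtrsim w$, the chain rule gives the bounds for $V$ and $E$. At order $k+1$ the derivative $d^{(k+1)}$ appears linearly. This proves (V$'$).

We first reach the level $w=S$. For $\ep\le v\le S$ the force is the constant $c$, so we consider the explicit function
\[
v=\tfrac c2t^2+\av{\hat q},\qquad\hat q=\hat g-\tfrac c2\hat E .
\]
On $\hat I$ we have $|\hat E'|\lesssim\varpi^{-2\gamma}$, with a constant independent of $\xi_0$. Hence $\hat q$ also satisfies (G2). For large $S$, the free wave $\av{\hat q}$ therefore has a level disk at level $S$, with profile $\hat q$.

Now increase $c'$ from $0$ to $c$ in $\frac{c'}2t^2+\av{\hat q}$. By \eqref{e:const} the profile at level $S$ is $\hat q+\frac{c'}2E$. As long as (V$'$) applies, its distance from $\hat g$ in $\|\cdot\|_{S,k}$ is $\lesssim1$, and so is less than $\delta_2S/2$. By continuity the disk persists up to $c'=c$. Absorbing the last term in (V$'$), we obtain
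\begin{equation}\label{e:start}
\|g_S-\hat g\|_{S,k}\lesssim1,\qquad\|g_S-\hat g\|_{S,k+1}\lesssim M+C_h .
\end{equation}

The explicit function is the true solution between the two disks, provided that $\ep\le v\le S$ there. The lower bound holds because the fundamental solution in $\R^3$ is positive, $c>0$, and $v-\ep$ vanishes on the first disk with positive time derivative.

For the upper bound, let $t_S$ be the time at which the second disk meets the axis. Suppose that $v\ge S$ at a point strictly before this disk, so that $x<t_S$. At such a point $\av{\hat q}\ge\hat q(x)$. Indeed, $\hat q(x)\lesssim1$ if $x\notin\hat I$, and otherwise $\hat q(x)$ is the minimum of $\hat q$ on $[x,\bar y]$. Hence
\[
v_x=\frac{ct}2+\frac{\av{\hat q}-\hat q(x)}{y-x}>0 .
\]
So $v$ increases along the incoming ray until this ray meets the second disk or the axis. The first case is absurd. So is the second, because $v(t,0)=\frac c2t^2+\hat q(t)<S$ for $t<t_S$.

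For $w\ge S$ we use \eqref{e:ode}, that is $\partial_wg_w=-f(B-w)V$. The integral of $|f(B-w)|$ over $[0,2B]$ is at most $2$. For $w\geq2B$ we have $|f(B-w)|\le3w^\mu$ by \eqref{e:power}. Since $\rho^2/w=w^{-\mu-\nu}$, as long as (V$'$) applies we get
\begin{equation}\label{e:focus}
\|g_w-\hat g\|_{w,k}\lesssim1+\int_S^w|f(B-w')|\,(w')^{-\mu-\nu}\,dw'\lesssim w^{1-\nu}.
\end{equation}
For $w\le\Lambda/2$ this is less than $\delta_2w/2$ if $S$ is large. For $w>\Lambda/2$ the constants depend on $B$, and the same holds if $h$ is small. By continuity, the disks exist and \eqref{e:focus} holds up to $\bar w$. Since $\int_S^{\bar w}|f(B-w)|w^{-\mu-\nu-1}dw\lesssim1$, Gronwall's lemma, (V$'$) and \eqref{e:start} also give
\begin{equation}\label{e:focustop}
\|g_{\bar w}-\hat g\|_{\bar w,k+1}\le C_B\,\bar w^{1-\nu}(M+C_h).
\end{equation}

\subsection{Step 7. Closing the loop.}
We pass to the variables of $\tilde u$, in which the cone is $\{y\le4\}$ and the last disk is $\{\tilde u=B-5\}$. On that disk $\omega\ge\ell/C_B$ and $\varpi^{2/k}\le C_Bh^2$. Also $\bar w^{1-\nu}/A=o(1)$. By (G1), (G3), \eqref{e:focus} and \eqref{e:focustop}, its profile $\tilde g$ is defined on an interval close to $[-14,4]$ and satisfies
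\begin{equation}\label{e:new}
\|\tilde g-B-d_\lambda\|_{C^k}\le C_B\vartheta,\qquad\|\tilde g-B\|_{C^{k+1}}\le o(1)M+C_h .
\end{equation}

While $\tilde u\in[B-S,B-\ep]$ the force is $\tilde c=o(1)$. By \eqref{e:const} and (V),
\[
\tilde u=-\tfrac{\tilde c}2t^2+\av{\bar q},\qquad\text{where $\bar q$ also satisfies \eqref{e:new}.}
\]
This function is $C^1$-close to $B+\av{d_\lambda}$. The free wave $\av{d_\lambda}$ vanishes on the entry surface of $q_\lambda$, with positive time derivative. In the past of that surface it is negative, again by positivity of the fundamental solution, and in the region considered it is at least $-20$. Hence $\tilde u$ stays in $[B-S,B-\ep]$ until it reaches a level disk $\{\tilde u=B-\ep\}$ close to the entry surface. The profile of this disk is $\bar q-\frac{\tilde c}2E$. The continuity argument used for \eqref{e:start}, with (V) in place of (V$'$), shows that it satisfies \eqref{e:new} too.

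Next $\tilde u$ climbs the wall of $\tilde f$. We take $C_B\vartheta\le\Delta$ and apply (P). We reach a level disk $\{\tilde u=B\}$ with
\[
\|d-d_\lambda\|_{C^k}\le C\Delta,\qquad\|d\|_{C^{k+1}}\le o(1)M+C_h ,
\]
where $C$ depends only on $q_0$. From this disk up to $t=\frac14$ we have $\tilde u=B+U[\tilde q]$ with $\tilde q=d+E$, because $0\le U[\tilde q]<\frac14$ there.

By the choice of $M_0$, $\|\tilde q\|_{C^k}\le M_0$. By (V), $\|\tilde q\|_{C^{k+1}}\le o(1)M+C_h$. This is at most $M$ if we choose first $h$ small and then $M\ge2C_h$. As $\Delta\to0$ we have $\tilde q\to q_\lambda$ uniformly, and so in $C^{k-1}$ by interpolation. The rate depends only on $q_0$. We may therefore fix $\Delta$ so that
\[
\|\tilde q-q_\lambda\|_{C^{k-1}}\le\delta/2,\qquad|J(\tilde q)-\lambda|\le\delta_1 .
\]

It remains to choose $\lambda$. The function $e$ depends continuously on $\lambda$ in $C^\infty$. Hence so do $u$, $y_c$ and $\tilde q$. By Brouwer's theorem, the map $\lambda\mapsto\lambda-J(\tilde q)$ has a fixed point in $\{|\lambda|\le\delta_1\}$. For this $\lambda$ we have $J(\tilde q)=0$, so $\tilde q\in\mathcal Q$. The regions examined in Steps 4--7 cover $\Omega$, and (S) is proved.

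\section{Proofs of Theorem \ref{t:main} and Theorem \ref{t:main-2}}\label{s:proofs}

\subsection{Step 8. The cascade.}
We start from $q_0$ and from a prepared $f_0$ which, on $[0,B-\ep]$, lies between $(1-\theta)c(s/B)^7$ and $(1+\theta)c(s/B)^7$. Such an $f_0$ exists if $c$ is small, because $S/B$ is small. We apply (S) repeatedly, and call $\ell^{(n)},A^{(n)},y_c^{(n)}$ the numbers obtained at stage $n$. Put $A_0=L_0=1$, $t_0=0$ and
\[
A_{n+1}=A^{(n)}A_n,\qquad L_{n+1}=\ell^{(n)}L_n,\qquad t_{n+1}=t_n+y_c^{(n)}L_n .
\]
Each stage extends the previous nonlinearity, and $A_n\to\infty$. We thus get a single odd $f\in C^\infty(\R)$ such that the nonlinearity of stage $n$ is $f_n(s)=L_n^2A_n^{-1}f(A_ns)$.

The times $t_n$ converge to some $T$, and $T\le t_n+\frac72L_n$ for all $n$. The rescaled regions $\Omega$ therefore cover the cone $\{\frac14\le t<T,\ r\le T-t\}$. In this cone we obtain a smooth solution $u$ with
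\[
(-1)^nu\big(t_n+\tfrac14L_n,\,0\big)\ge BA_n .
\]

\subsection{Step 9. Estimates on $f$.}
On $[B,A^{(n)}B]$ each derivative of $f_n$ is bounded uniformly in $n$. Indeed $h$ and $\ep$ are fixed, and $\lambda,m,\alpha,\beta,\kappa,\ell,A$ range over compact sets. Hence
\[
|f^{(j)}|\le C_jA_n^{1-j}L_n^{-2}\quad\text{on }[BA_n,BA_{n+1}],
\]
where now $C_j$ depends on all the parameters. Since $p-1>2/\gamma$, we have $\ell^{-2}\le A^{p-1}$ for small $h$, and so $L_n^{-2}\le A_n^{p-1}$. As $A_{n+1}/A_n$ is bounded, this gives the bounds on $f^{(j)}$ in (a).

The inequality $sf\ge6F$ is invariant under our rescalings, so we check it within one stage. For $B\le s\le A(B-\ep)$, we use \eqref{e:power} and $F(B)\le1\le2B/(\mu+1)$ to get
\[
F(s)\le\frac{1+\theta}{\mu+1}\,2s\Big(\frac sB\Big)^\mu\le\frac{sf(s)}{\mu_1}.
\]
The inequality $F\le sf/\mu_1$ also holds for $f_0$ on $[0,B-\ep]$, because $\mu<7$. In particular $F(B-\ep)\le Bc/\mu_1$ at every stage.

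On the wall let $\bar f=c+(2-c)\eta\le f$. This function is nondecreasing and is larger than both $c$ and $\eta$. Therefore
\[
F(s)\le\frac{Bc}{\mu_1}+\ep\bar f+\Delta\eta\le\Big(\frac B{\mu_1}+2\Big)f(s)\le\frac{sf(s)}6 ,
\]
if $B$ is large, since $\mu_1>6$. This proves (a).

\subsection{Step 10. Compact supports and higher dimensions.}
At time $t_n+\frac14L_n$, stage $n$ provides Cauchy data on the ball $\{r\le\frac{15}4L_n\}$. The section of the cone has radius $T_n:=T-t_n-\frac14L_n\le\frac{13}4L_n$. We multiply the data by a cutoff at scale $L_n$ which equals $1$ on this section and is supported in the ball. We call the result $(u_0^n,u_1^n)$. After a translation in time, (c) follows from Step 8 and finite speed of propagation.

In the variables of stage $n$ these data are bounded in $C^1\times C^0$, and the potential is at most $2$ on their range. Their energy and the square of their $H^1\times L^2$ norm are therefore at most $C_BA_n^2L_n$. Since $A^2\ell\lesssim\ell^{1-2\gamma}\asymp h$, this tends to $0$. This proves (b), and with it Theorem \ref{t:main}.

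For $d>3$ we extend the data as constants in the additional variables, and cut them off in those variables outside the ball of radius $4L_n$. Inside the backward cone the solution is unchanged. The square of the $H^1\times L^2$ norm is now $O(A_n^2L_n^{d-2})$. Given any smooth compactly supported data in $\R^d$, $d\ge3$, we add a translate of these data with disjoint support. By finite speed of propagation the sum has no smooth solution on $[0,T_n]\times\R^d$. Letting $n\to\infty$ proves Theorem \ref{t:main-2}.

\end{document}
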